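# Kemperman's structure theorem for every excess

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kemperman described the pairs of finite subsets of an abelian group with $|A+B|<|A|+|B|$, and Grynkiewicz described those with $|A+B|=|A|+|B|$. We prove a structure theorem for $|A+B|=|A|+|B|+r$, valid for every $r$, every abelian group and all sizes of $A$ and $B$. The quasi-periodic decomposition is exact, and its elementary part is determined up to $O(r)$ elements. It follows that every such pair is within $O(r)$ elements of a pair classified by Kemperman or Grynkiewicz. The constants are absolute and explicit, and the linear order is best possible.

## 1. Introduction

Let $A,B$ be finite nonempty subsets of an abelian group $G\ne0$. Their *excess* is $r=|A+B|-|A|-|B|$. A set $X$ is *$H$-periodic* if $X+H=X$, and *periodic* if this holds for some subgroup $H\neq0$. The empty set counts as periodic.

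### Previous results

In an arbitrary abelian group, exact descriptions are known for $r\le 0$.

* Kneser's theorem and Kemperman's structure theorem [10] describe the case $r<0$. Hamidoune [8] approached this case through hyper-atoms, and Boothby, DeVos and Montejano [1] gave another proof.
* Grynkiewicz [5] settled $r=0$; see also Hamidoune [9].

For $r>0$, the closest results are either qualitative or restricted to special groups.

* Griesmer [4], extending a theorem of Tao [14], proved a stability theorem which for finite $G$ gives the following. For each $\varepsilon>0$ there is $\delta>0$ such that, if $|A|,|B|>\varepsilon|G|$ and $r\le\delta|G|$, then changing fewer than $\varepsilon|G|$ elements produces a pair of excess at most $0$. The proof uses ultraproducts and gives no value of $\delta$.
* In $\mathbb Z$ there is the $3k-4$ theorem, stated in §2. In $\mathbb Z/p\mathbb Z$, Grynkiewicz [7] obtained its conclusion when $r\le 0.01\min(|A|,|B|)-3$ and $|A+B|\le p-r-3$.
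* For $A=B$ in a cyclic group, Lev [11] described the sets with $|2A|<\frac94|A|$, improving on Deshouillers and Freiman [2].

### New results

A *model* is a triple $(A',B',D')$ of finite nonempty sets with
$$A'+B'\subseteq D',\qquad |D'|\le|A'|+|B'|.$$
The pair $(A',B')$ then has excess at most $0$, so it is described by the theorems of Kneser, Kemperman and Grynkiewicz. The *distance* from $(A,B)$ to the model is
$$|A\triangle A'|+|B\triangle B'|+|(A+B)\triangle D'|.$$
This distance is always at least $r$. We prove the converse, up to a constant factor.

**Theorem 1 (linear stability).** *Every pair of excess $r\ge1$, in any abelian group, is within distance $10^{11}r$ of a model.*

So in the statement of Griesmer quoted above, any $\delta<10^{-11}\varepsilon$ works. Moreover, the density hypothesis is unnecessary and the error does not depend on $|G|$.

Theorem 1 follows from a structure theorem of the same shape as Kemperman's. Call $(A,B)$ *non-extendible* if no element can be added to $A$ or to $B$ without enlarging $A+B$. Any pair can be enlarged to a non-extendible one with the same sumset, and the stabilizer of the sumset can then be factored out.

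**Theorem 2 (structure).** *Let $(A,B)$ be non-extendible, of excess $r$, with $A+B$ aperiodic. Put $n=10^{10}(r+2)$. There are a subgroup $L\ne0$ and $L$-cosets $\alpha,\beta$ such that $A_0=A\cap\alpha$ and $B_0=B\cap\beta$ are nonempty and the following hold.*

*(a) The sets $A\setminus\alpha$ and $B\setminus\beta$ are $L$-periodic, and $\alpha+\beta$ has a unique expression in $(A+L)/L+(B+L)/L$.*

*(b) $|A_0+B_0|=|A_0|+|B_0|+r$.*

*(c) At least one of the following holds.*

* *(I) One of $A_0$, $B_0$, $(\alpha+\beta)\setminus(A_0+B_0)$ has at most $n$ elements.*
* *(II) There are arithmetic progressions $P,Q$ with the same difference such that $A_0\subseteq P\subseteq\alpha$, $B_0\subseteq Q\subseteq\beta$, $|P+Q|=|P|+|Q|-1$, and $|P\setminus A_0|,\,|Q\setminus B_0|\le r+1$.*
* *(III) $(A_0,B_0)$ is within distance $n$ of a model whose sets lie in $\alpha,\beta,\alpha+\beta$ respectively and are periodic under a common nonzero subgroup.*

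Away from periodic sets, the error term is exactly optimal.

**Corollary 3.** *Let $(A,B)$ have excess $r\ge-1$. Suppose that each of $A$, $B$, $A+B$ differs from every periodic set in more than $2\cdot10^{10}(r+2)$ elements. Then there are $A'\supseteq A$ and $B'\supseteq B$ with*
$$|A'+B'|=|A'|+|B'|-1,\qquad |A'\setminus A|\le r+1,\qquad |B'\setminus B|\le r+1.$$

The integer sets $A=B=\{0,2,\dots,2r+2\}\cup[2r+3,m]$, with $m$ large, show that $r+1$ cannot be lowered. Taking $B=[0,r+1]$ and $A$ a union of two long, distant intervals shows that the threshold must grow at least linearly in $r$.

Grynkiewicz [5, §4] raises the problem of general $r$ for sets far from periodic, with a one-sided distance and threshold $r+3$. Our hypothesis is stronger than his. We have not optimized the constants, and we do not improve the constants of [7, 11] in their special settings. Nor do we treat compact groups or popular sumsets, as [4] does.

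**Sources of ideas.** Trios, and filling a coset by submodularity, come from [1]. Atoms and their intersection property are Hamidoune's [8, 9]. Shrinking one summand before finding a character is a strategy of Kneser and Tao [14]. Lemma 12 is an argument of Olson's type. Lifting along a character is the rectification method of Freiman, as in [2, 3], and reduction modulo an extreme element is the device of Lev and Smeliansky [12].

## 2. Preliminaries

Write $\operatorname{Stab}(X)$ for the stabilizer of $X$, and $jX$ for the $j$-fold sumset. For a coset $\alpha$, put $X_\alpha=X\cap\alpha$. Define
$$h_H(X)=|X+H|-|X|,\qquad N_X(g)=|(X+g)\setminus X|.$$
The function $N_X$ is even and subadditive. If $X$ differs from an $H$-periodic set in at most $s$ elements, then $N_X\le s$ on $H$.

We quote three results. All sets in them are finite and nonempty.

**Kneser's theorem** [13, Ch. 4]. If $H=\operatorname{Stab}(X+Y)$, then $|X+Y|\ge|X+H|+|Y+H|-|H|$.

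**Kneser's union lemma** [13, Ch. 4]. If $D=D_1\cup\dots\cup D_k$, then
$$|D|+|\operatorname{Stab}(D)|\ge\min_i\big(|D_i|+|\operatorname{Stab}(D_i)|\big).$$

**The $3k-4$ theorem** (Freiman, Lev–Smeliansky, Stanchescu; see [6] or [7, Theorem 1.1]). If $X,Y\subseteq\mathbb Z$ have excess $r\le\min(|X|,|Y|)-4$, then they lie in progressions with a common difference and of lengths at most $|X|+r+1$ and $|Y|+r+1$.

We record a consequence of Kneser's theorem. Suppose that $Z-Z$ generates a finite group $K$, that $Y\neq\emptyset$ lies in a $K$-coset, and that $Z+Y$ is not a full $K$-coset. Then $H=\operatorname{Stab}(Z+Y)$ is a proper subgroup of $K$. So $Z$ meets at least two $H$-cosets, and
$$|Z+Y|-|Y|\ \ge\ |Z+H|-|H|+h_H(Y)\ \ge\ |Z|/2+h_H(Y).\tag{1}$$
By induction,
$$|jZ|\ge\min(|K|,\ j|Z|/2).\tag{2}$$

### Trios

Until §6, $G$ is finite. A *trio* is a triple $T=(A,B,C)$ of subsets of $G$, possibly empty, with $0\notin A+B+C$. Its *excess* is
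$$e(T)=|G|-|A|-|B|-|C|.$$
Inclusions and differences of trios are taken coordinatewise, and sizes are summed over the three coordinates. The distance between $T$ and $P$ is $|T\setminus P|+|P\setminus T|$. Note that
$$|P\setminus T|=|T\setminus P|+e(T)-e(P).\tag{3}$$
A trio is *periodic* if its three sets are $H$-periodic for a common $H\ne0$.

In a maximal trio, each set is the negative of the complement of the sum of the other two. Hence the three sets have the same stabilizer $H$, called the *period*. The excess is then a multiple of $|H|$, and it is at least $-|H|$ by Kneser's theorem.

Enlarging each of the three sets in turn as far as possible gives a maximal trio, and preserves periodicity. In particular, every trio of excess at most $-2$ lies in a periodic trio of negative excess.

A *conflict modulo $H$* is a triple $(\alpha,\beta,\gamma)$ of $H$-cosets with sum zero in $G/H$ and with $A_\alpha,B_\beta,C_\gamma$ nonempty. We use two facts.

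* **(C1)** In a conflict, any two of $A_\alpha,B_\beta,C_\gamma$ have total size at most $|H|$. Otherwise their sum would be a full coset.
* **(C2)** If $T$ is maximal, a coset that meets $A$ and is the first entry of no conflict is contained in $A$. The same holds for $B$ and $C$.

Let $T$ be maximal and aperiodic. By (C2), it has a conflict modulo every $H\neq0$. Suppose it has exactly one, $(\alpha,\beta,\gamma)$. Subtracting coset representatives with sum $0$ turns $(A_\alpha,B_\beta,C_\gamma)$ into a trio $T_0$ in $H$, the *local trio*. The rest of $T$ is $H$-periodic by (C2). Any enlargement or period of $T_0$ would give one of $T$. Thus $T_0$ is maximal and aperiodic, and
$$e(T_0)\equiv e(T)\pmod{|H|}.\tag{4}$$

We say that $T$ *reduces to $T_0$ via $H$* if the conflict is unique and $e(T_0)=e(T)$. Reduction via $G$ is trivial. Reduction is transitive, since a conflict modulo a subgroup of $H$ lies inside a conflict modulo $H$.

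**Theorem 4.** *Let $T$ be a maximal aperiodic trio of excess $r$ in a finite abelian group $G\neq0$, and let $n=10^{10}(r+2)$. Then $T$ reduces, via some $L\ne0$, to a trio $T_0$ satisfying one of the following.*

* *(I) One of its sets has at most $n$ elements.*
* *(II) $L$ is cyclic with a generator $d$. Each of the three sets lies in a progression of difference $d$ with at most $r+1$ further elements. Any two of these progressions have total length less than $|L|$.*
* *(III) $T_0$ is within distance $n$ of a periodic trio in $L$ of excess at most $0$.*

## 3. Excluding approximate periodicity

**Lemma 5 (rounding).** *Let $T=(A,B,C)$ be a trio and $H$ a subgroup with $|H|>e(T)$. Suppose that $N_A,N_B,N_C\le s$ on $H$. Then some $H$-periodic trio $P$ has $e(P)\le0$ and $|T\setminus P|\le6s$.*

*Proof.* Choose $\theta$ uniformly in $[1/3,2/3]$, and assign the thresholds $\theta,1-\theta,0$ to $A,B,C$ in a uniformly random order. Replace each set by the union of the $H$-cosets in which its density exceeds its threshold. By (C1), the result $P$ is a trio.

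A coset of density $x>0$ is selected with probability $\frac13+\frac23\Pr(\theta<x)$. This equals $\frac13$, $2x-\frac13$ and $1$ on $(0,\frac13]$, $[\frac13,\frac23]$ and $[\frac23,1]$ respectively, so it is at least $x$. Hence some outcome has $e(P)\le e(T)<|H|$. Since $|H|$ divides $e(P)$, this outcome has $e(P)\le0$.

Elements are lost from only two of the sets, and only in cosets of density at most $2/3$. If $x_\alpha$ is the density of $A$ in $\alpha$, then
$$s\ge\frac1{|H|}\sum_{g\in H}N_A(g)=\sum_\alpha|A_\alpha|(1-x_\alpha).$$
So $A$ loses at most $3s$ elements, and the same bound holds for $B$ and $C$. ∎

We now begin the proof of Theorem 4. Put $\rho=r+2\ge1$, so that $n=10^{10}\rho$. Reduce via a subgroup of minimum order, rename the local trio $T=(A,B,C)$ and its group $G$, and suppose that (I) and (III) fail. **Through the end of §5 we may therefore assume:**

* **(H1)** $T$ is maximal and aperiodic, and it reduces via no proper nonzero subgroup.
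* **(H2)** $n<|C|\le|A|,|B|$.
* **(H3)** No periodic trio of excess at most $0$ is within distance $n$ of $T$.

We must prove (II). The first step is to strengthen (H3) to a one-sided statement.

**Lemma 6.** *No periodic trio $P$ satisfies $e(P)\le0$ and $|T\setminus P|\le n/13$.*

*Proof.* Put $s=n/13$. Suppose $P$ exists. We may take it maximal, with period $H\ne0$. If $e(P)\ge-10s$, then (3) contradicts (H3). Therefore
$$e(P)=-|H|,\qquad |H|>10s,\qquad |P\setminus T|\le|H|+2s.$$

In this proof, each coset is considered together with its coordinate. Call a coset *outer* if it meets $T$ but is not in $P$. Call two cosets of $P$ in different coordinates a *bad pair* if together they contain at least $|H|$ elements of $P\setminus T$. By maximality of $P$, each outer coset sums to zero with two cosets of $P$ in the other coordinates. Any two such cosets form a bad pair, by the argument for (C1).

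Since $T$ is maximal and aperiodic, $T\not\subseteq P$. Take an outer coset $\alpha$, say in the first coordinate, and a corresponding bad pair $\beta,\gamma$. Note that $H\ne G$, because $|A|>s$. The other cosets of $P$ contain at most $2s$ elements of $P\setminus T$ in total.

If $|B_\beta|\le2s$, deleting $\beta$ from $P$ gives a periodic trio of excess $0$ within distance $6s+r$ of $T$, contrary to (H3). So $|B_\beta|>2s$, and likewise $|C_\gamma|>2s$. It follows that $\beta,\gamma$ is the only bad pair, and hence that $\alpha$ is the only outer coset.

Every conflict contains an outer coset, so $(\alpha,\beta,\gamma)$ is the only conflict. Its local excess lies in $[-s,2s]$, since $|A_\alpha|\le s$ and $|H|-2s\le|B_\beta|+|C_\gamma|\le|H|$. By (4) the local excess equals $r$, contradicting (H1). ∎

**Lemma 7.**

*(a) If $N_C(x)\le n/13$, then $N_A(x),N_B(x)\le N_C(x)+\rho$.*

*(b) There is no subgroup $H$ with $|H|>\rho$ on which $N_C\le n/100$.*

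*Proof.* (a) The triple $P=(A\cup(A-x),\,B,\,C\cap(C+x))$ is a trio. It has $|T\setminus P|=N_C(x)$ and $e(P)=r-N_A(x)+N_C(x)$. If $e(P)\le-2$, it extends to a trio forbidden by Lemma 6. This gives the bound for $A$, and $B$ is symmetric.

(b) By (a), Lemma 5 would apply with $s=n/100+\rho$. As $6s<n/13$, this contradicts Lemma 6. ∎

## 4. A small generating set of small excess

For $X\subseteq G$, put
$$f(X)=|X+C|-|X|-|C|,\qquad X^*=-\big(G\setminus(X+C)\big).$$
Thus $X^*$ is the largest set for which $(X,X^*,C)$ is a trio, and this trio has excess $f(X)$. We have $A^*=B$, $B^*=A$ and $f(A)=f(B)=r$. Call $X$ *admissible* if $X$ and $X^*$ are nonempty.

The function $f$ is translation invariant and submodular:
$$f(X\cap Y)+f(X\cup Y)\le f(X)+f(Y).$$
Since $|X|+|X^*|+f(X)$ is constant, it follows that
$$|(X\cup Y)^*|\ge|X^*|-|Y\setminus X|+f(X\cap Y)-f(Y).\tag{5}$$
For a subgroup $H$ we have
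$$f(H)=h_H(C)-|H|\equiv-|C|\pmod{|H|}.\tag{6}$$
If $X$ is admissible and $H=\operatorname{Stab}(X+C)$, then $H$ and $X+H$ are admissible, and Kneser's theorem gives
$$f(X)\ge f(H)+h_H(X).\tag{7}$$
Finally, if $(\alpha,\beta,\gamma)$ is the only conflict modulo some subgroup, then its local excess is $f(A_\alpha)$. This holds because the local trio is maximal and $C\setminus\gamma$ is a union of cosets.

**Lemma 8.** *For every subgroup $H$, some $H$-coset $\alpha$ meeting $A$ has $f(A_\alpha)\ge-1$. The same holds for $B$.*

*Proof.* The aperiodic set $D=A+B=-(G\setminus C)$ is the union of the sets $D(\alpha)=A_\alpha+(A_\alpha)^*$, because $B\subseteq(A_\alpha)^*$. By Kneser's theorem,
$$|D(\alpha)|+|\operatorname{Stab}(D(\alpha))|\ge|A_\alpha|+|(A_\alpha)^*|=|D|-f(A_\alpha).$$
Now apply the union lemma. ∎

**Lemma 9.** *The set $C-C$ generates $G$, and $f(X)>-2\rho$ for every admissible $X$.*

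*Proof.* Suppose that $H=\langle C-C\rangle$ is proper. Summing over the $H$-cosets that meet $A$ gives
$$|C|+r=\sum_\alpha\big(|A_\alpha+C|-|A_\alpha|\big).$$
By Lemma 8, one term is at least $|C|-1$. The others therefore total at most $r+1<|C|/2$. By (1), any $\alpha$ occurring in a conflict contributes at least $|C|/2$. Hence there is exactly one conflict $(\alpha,\beta,\gamma)$. By (C2) all other terms vanish, so $f(A_\alpha)=r$. This contradicts (H1).

Next, let $-\delta$ be the minimum of $f$ on admissible sets, and suppose that $\delta\ge2\rho$. By (7), some admissible subgroup $H$ has $f(H)=-\delta$. Choose one of minimum order.

By (6), $|H|\ge\delta$, and every $H$-coset meeting $C$ contains at least $\delta$ elements of $C$. Since $C$ meets at least two cosets, (6) also gives $|C|>|H|$.

Take $\alpha$ from Lemma 8, and put $X=A\cup\alpha$. Submodularity gives $f(X)\le r+1-\delta$. By (5), $|X^*|\ge|B|-|H|-1+\delta>0$, so $X$ is admissible. With $H'=\operatorname{Stab}(X+C)$, inequality (7) yields
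$$f(H')\le r+1-\delta,\qquad h_{H'}(X)\le r+1.$$

We claim that $H\le H'$. A translate of $H\cup H'$ lies in $X+H'$, so $H\cup H'$ is admissible. Hence
$$-\delta\le f(H\cap H')\le f(H)+f(H')-f(H\cup H')\le r+1-\delta.$$
In particular, $|H\cap H'|\ge\delta-r-1>r+1$. By (6), $f(H\cap H')$ and $f(H)$ are congruent modulo $|H\cap H'|$, so they are equal. Minimality of $H$ proves the claim.

Thus $h_H(X)\le r+1$. Every coset other than $\alpha$ that meets $A$ therefore contains at least $|H|-r-1$ elements of $A$. Since $\delta>r+1$, (C1) shows that every conflict modulo $H$ has first entry $\alpha$. The same argument for $B$ determines the second entry, so the conflict is unique. Its local excess satisfies
$$-1\le f(A_\alpha)\le f(A)+f(\alpha)-f(X)\le r.$$
By (4) it equals $r$, contradicting (H1). ∎

From now on, put $t=25\rho$.

**Lemma 10.** *Let $Z$ be admissible, with $|Z|\ge t$, $f(Z)\le4\rho$ and $K=\langle Z-Z\rangle\ne G$. Then there is an admissible subgroup $K_1\le K$ with $|K_1|\ge t$ and $f(K_1)\le f(Z)$, such that either $K_1\neq K$ or $|Z|\ge|K|-6\rho$.*

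*Proof.* Translate $Z$ into $K$. Summing over the $K$-cosets that meet $C$ gives
$$|Z|+f(Z)=\sum_\gamma\big(|Z+C_\gamma|-|C_\gamma|\big).\tag{8}$$
Call $\gamma$ *active* if $Z+C_\gamma\ne\gamma$. An inactive coset contributes $h_K(C_\gamma)$. By (1), at most two cosets are active.

*No active coset.* Then $Z+C=K+C$. So $K$ is admissible and $f(K)=f(Z)-(|K|-|Z|)$. Lemma 9 gives $|K|-|Z|\le6\rho$, and we take $K_1=K$.

*Two active cosets $\gamma_1,\gamma_2$.* Put $H_i=\operatorname{Stab}(Z+C_{\gamma_i})$. By (1) and (8),
$$h_{H_1\cap H_2}(C)\le4\rho,\qquad |Z+H_i|-|H_i|\le|Z|/2+4\rho<2|Z|/3.$$
The second inequality shows that $Z$ meets only two $H_i$-cosets for each $i$. Hence $|H_1\cap H_2|\ge|Z|/4>\rho$, contradicting Lemma 7(b).

*One active coset $\gamma$.* The subgroup $K_1=\operatorname{Stab}(Z+C_\gamma)$ is proper in $K$. It stabilizes $Z+C$, so it is admissible. By (1) and (8),
$$f(Z)\ge h_K(C\setminus\gamma)+h_{K_1}(C_\gamma)-|K_1|\ge f(K_1).$$

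It remains to exclude $|K_1|<t$. In that case $h_K(C\setminus\gamma)\le2t$. If $K+C=G$, then $|C|\ge|G|/2-2t$, which is impossible because $|G|\ge3|C|-1$ and $|C|>n$. So $K$ is admissible, and Lemma 9 gives
$$-2\rho<f(K)=h_K(C\setminus\gamma)-|C_\gamma|.$$
Thus $|C_\gamma|\le3t$, and $C$ differs from $(C\setminus\gamma)+K$ in at most $5t$ elements. This contradicts Lemma 7(b). ∎

**Lemma 11.** *No admissible subgroup $H$ has $|H|\ge t$ and $f(H)\le r$.*

*Proof.* Take a counterexample $H$ of minimum order. No proper subgroup $H'<H$ with $|H'|\ge t$ has $f(H')\le4\rho$. Indeed, Lemma 9 would give $|f(H')-f(H)|<6\rho<|H'|$, and then (6) would give $f(H')=f(H)$.

We have $h_H(C)\le|H|+r$. This has three consequences.

* By Lemma 7(b), $|H|+r>n/100$. In particular, $|H|>100t$.
* Since $C$ meets at least two cosets, $|C|\ge|H|-r$, and some coset contains at least $(|H|-r)/2\ge3t$ elements of $C$.
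* Every coset $\gamma$ meeting $C$ has $|C_\gamma|>6\rho$. Otherwise $C$ would differ from $(C\setminus\gamma)+H$ in at most $13\rho$ elements, contrary to Lemma 7(b).

Suppose that $|A_\alpha|\ge t$. By (5) and Lemma 9,
$$|(A\cup\alpha)^*|\ge|B|-|H|+t-2\rho-r>0.$$
Therefore $f(A_\alpha)\le f(A)+f(H)-f(A\cup\alpha)\le4\rho$. Apply Lemma 10 to $Z=A_\alpha$. By the first paragraph, $K_1=K=H$, so $|A_\alpha|\ge|H|-6\rho$. By (C1), $\alpha$ is the first entry of no conflict. The same argument applies to $B$.

Call a coset *sparse* for $A$ if it contains between $1$ and $t-1$ elements of $A$, and similarly for $B$. Since a conflict exists, so does a sparse coset. By symmetry, assume that $A$ has $k\ge1$ sparse cosets and $B$ has at most $k$. Let $B'$ be $B$ with its sparse cosets removed.

If $B'$ were empty, the coset containing at least $3t$ elements of $C$ would give $|B+C|\ge3|B|>|B|+|C|+r$. This is false, so $B'\ne\emptyset$. No coset meeting $B'$ is the second entry of a conflict, so $(A+H,B',C)$ is a trio. Thus $A+H$ is admissible and
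$$f(A+H)\le r-k(|H|-t)+kt<-2\rho,$$
contradicting Lemma 9. ∎

Put $S(s)=\{x:N_C(x)\le s\}$.

**Lemma 12.** *If $0<s\le|C|/4$ and $S(s)$ generates $G$, then $|S(s)|\le22s$.*

*Proof.* Since $\sum_x|C\cap(C+x)|=|C|^2$, we have $|S(|C|/4)|\le4|C|/3<|G|$. Let $j=\lfloor|C|/(4s)\rfloor\ge|C|/(8s)$. Then $jS(s)\subseteq S(|C|/4)$, so (2) gives $j|S(s)|/2\le4|C|/3$. ∎

**Lemma 13.** *There is a generating set $X$ with $0\in X$, $t\le|X|\le45t$ and $X-X\subseteq S(|X|+r)$.*

*Proof.* Consider the sets $X$ with $|X|,|X^*|\ge t$. This class contains $A$. Choose $X$ in it with $f(X)$ minimum, and then with $|X|$ minimum. Translate so that $0\in X$.

We have $f(X)\le r$, so $X$ generates $G$ by Lemmas 10 and 11. By (7) and Lemma 11, $|\operatorname{Stab}(X)|<t$. For $x,x'\in X$,
$$N_C(x-x')\le|X+C|-|C|\le|X|+r\le2|X|.$$
Since $X^{**}\supseteq X$, the set $X^*$ is in the class and $f(X^*)\le f(X)$. Hence $|X|\le|X^*|$.

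Let $Y\ne X$ be a translate of $X$. We claim that $|X\cap Y|<t$. Otherwise $X\cap Y$ is in the class, so $f(X\cap Y)>f(X)$, and therefore $f(X\cup Y)<f(X)$. But (5) gives $|(X\cup Y)^*|\ge|X|-|Y\setminus X|=|X\cap Y|\ge t$. So $X\cup Y$ is in the class, a contradiction.

By the claim and the Cauchy–Schwarz inequality,
$$\frac{|X|^2|C|^2}{|X+C|}\le\sum_g|X\cap(X+g)|\,|C\cap(C+g)|\le t|C|^2+t|X||C|.$$
If $|C|\le8|X|$, then $|X+C|\le10|X|$, and we obtain $\frac1{10}\le\frac t{|X|}+\frac t{|C|}\le\frac{9t}{|C|}$. This contradicts (H2).

So $2|X|<|C|/4$, and Lemma 12 gives $|X-X|\le44|X|$. Finally,
$$|X|^2=\sum_{g\in X-X}|X\cap(X+g)|\le t|X|+44t|X|.\qquad∎$$

## 5. Finding the progressions

Put $M=2\cdot10^6\rho$.

**Lemma 14.** *There are a surjective homomorphism $\varphi:G\to\mathbb Z/q\mathbb Z$ with kernel $H$, an integer $\ell\ge1$, and an element $w$ with $\varphi(w)=\ell$, such that $\nu=\ell|H|\le10^5\rho$ and, for $Y\in\{A,B\}$,*
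$$N_Y\le M\ \text{ on }\varphi^{-1}([-\ell,\ell]),\qquad N_Y(w)\le\tfrac32\nu.$$

*Proof.* Take $X$ from Lemma 13. Put $m=|X|\le1125\rho$ and $V=X-X\subseteq S(2m)$.

*A character.* Applying (2) to $V$ with $j=\lfloor|C|/(8m)\rfloor$ gives $|S(|C|/4)|\ge|C|/32$. Write $\widehat C(\chi)=\sum_{c\in C}\chi(c)$. Since $|C|\le|G|/2$, Parseval's identity gives
$$\frac{|C|^3}{512}\le\sum_g\Big(|C\cap(C+g)|-\frac{|C|^2}{|G|}\Big)^2=\frac1{|G|}\sum_{\chi\ne1}|\widehat C(\chi)|^4\le|C|\max_{\chi\ne1}|\widehat C(\chi)|^2.$$
Fix $\chi\ne1$ with $|\widehat C(\chi)|\ge|C|/23$. We have $|\chi(x)-1|\,|\widehat C(\chi)|\le2N_C(x)$. So for $x\in X$ we can write $\chi(x)=e^{2\pi iy(x)}$, with $y(x)$ rational and $|y(x)|\le23m/|C|$.

*Lifting.* Let
$$\tilde X=\{(x,y(x)):x\in X\}\subseteq G\times\mathbb Q,\qquad \tilde V=\tilde X-\tilde X,\qquad \Gamma=\langle\tilde X\rangle.$$
Since $X$ generates $G$, the first projection $p:\Gamma\to G$ is onto. Since also $\chi\neq1$, the second projection has infinite cyclic image. Rescale it to a surjection $\psi:\Gamma\to\mathbb Z$, and write $\ker\psi=H\times\{0\}$.

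Write $\psi(\ker p)=q\mathbb Z$. Here $q\ge1$, because $\ker p$ has finite index. The rule $\varphi(p(g))=\psi(g)\bmod q$ defines a surjection $G\to\mathbb Z/q\mathbb Z$ with kernel $H$.

Two elements of $\Gamma$ with the same image under $p$ have second coordinates differing by an integer. Since $3200\cdot23m<|C|$, the map $p$ is injective on $800\tilde V$. Lemma 12 therefore gives
$$|800\tilde V|\le|S(1600m)|\le35200m.\tag{9}$$

*Reduction modulo an extreme element.* Choose $\tilde w\in\tilde V$ with $\ell=\psi(\tilde w)$ maximum, and put $w=p(\tilde w)$. Then $\ell\ge1$ is the diameter of $\psi(\tilde X)$. Let $\pi$ be the quotient map onto $\Gamma/\langle\tilde w\rangle$, a group of order $\nu=\ell|H|$. It is at most two-to-one on $\tilde X$, so $|\pi(\tilde V)|\ge m/2$.

Every finite $Z\subseteq\Gamma$ satisfies $|Z\cup(Z+\tilde w)|\ge|Z|+|\pi(Z)|$. Applying this to $Z=j\tilde V$ for $400\le j<800$, and using (9), gives $|\pi(400\tilde V)|\le88m$. On the other hand, (2) gives $|\pi(400\tilde V)|\ge\min(\nu,100m)$. Hence $\pi(400\tilde V)$ is the whole quotient, and $\nu\le88m\le10^5\rho$.

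Every $g\in\Gamma$ with $|\psi(g)|\le\ell$ thus lies in $400\tilde V+k\tilde w$ for some $k$, and necessarily $|k|\le401$. So $N_C\le1602m$ on $\varphi^{-1}([-\ell,\ell])$. Lemma 7(a) gives $N_A,N_B\le M$ there, and Lemma 7(b) gives $|H|\le\rho$.

Finally, $25\rho\le m\le(\ell+1)|H|\le\nu+\rho$. Hence
$$N_Y(w)\le m+r+\rho\le\nu+3\rho\le\tfrac32\nu.\qquad∎$$

Note that $q>10\ell$, since $q|H|=|G|>n$. An *arc* is the image in $\mathbb Z/q\mathbb Z$ of an integer interval. It may be empty or the whole group.

**Lemma 15.** *For $Y\in\{A,B\}$ there is an arc $I_Y$ with $|Y\triangle\varphi^{-1}(I_Y)|\le21M$.*

*Proof.* For $i\in\mathbb Z/q\mathbb Z$, let $W_i=\varphi^{-1}([i,i+\ell-1])$, a window of size $\nu$. Put $u(i)=|Y\cap W_i|$. Since $\varphi(w)=\ell$,
$$\sum_i|u(i+1)-u(i)|\le|Y\triangle(Y+w)|\le3\nu.$$
Call $i$ *high* if $u(i)\ge0.9\nu$ and *low* if $u(i)\le0.1\nu$. A cyclic pattern high, low, high, low would force total variation at least $3.2\nu$. So some arc $I$ contains every high index and no low index. For every $i$,
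$$|u(i)-\nu1_I(i)|\le\frac{10}\nu\,u(i)(\nu-u(i)).$$

The product $u(i)(\nu-u(i))$ counts the pairs $(g,g')\in W_i^2$ with $g\in Y$ and $g'\notin Y$. There are at most $2\nu$ possible differences $g'-g$. Each difference arises from at most $M$ such pairs in $G$, and each pair lies in at most $\ell$ windows. Therefore
$$\sum_i|u(i)-\nu1_I(i)|\le20\ell M.$$

The left side counts the pairs $(i,g)$ with $g\in W_i$ and $1_Y(g)\ne1_I(i)$. For all but at most $2\nu$ elements $g$, each of the $\ell$ windows $W_i$ containing $g$ has $1_I(i)=1_I(\varphi(g))$. Thus $|Y\triangle\varphi^{-1}(I)|\le20M+2\nu\le21M$. ∎

**End of the proof of Theorem 4.** Write $I_A=[a_0,a_1]$ and $I_B=[b_0,b_1]$, and put $k=\lfloor42M/|H|\rfloor$. By (H2), both arcs have more than $k$ elements. Define
$$A^\circ=\varphi^{-1}([a_0,a_1-k]),\qquad B^\circ=\varphi^{-1}([b_0+k,b_1]).$$
Let $a\in A^\circ$ and $b\in B^\circ$. There are more than $42M$ elements $x\in\varphi^{-1}([0,k])$. By Lemma 15, one of them has $a+x\in A$ and $b-x\in B$. Hence $A^\circ+B^\circ\subseteq A+B$, and so $C^\circ=-(G\setminus(A^\circ+B^\circ))$ contains $C$.

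The trio $P=(A^\circ,B^\circ,C^\circ)$ is $H$-periodic and has excess $-|H|$. Also $|T\setminus P|\le126M<n/13$. By Lemma 6, $H=0$. We may therefore identify $G$ with $\mathbb Z/q\mathbb Z$, and $P$ consists of three arcs of total length $q+1$. By (3), its distance from $T$ is at most $E=253M$. Each of its arcs has more than $n-E>10E$ elements.

Suppose that $g$ has cyclic distance more than $E$ from $A^\circ$. Then $-g$ has more than $E$ representations in $B^\circ+C^\circ=G\setminus(-A^\circ)$. At most $E$ of them use an element of $P\setminus T$. So $-g\in B+C$, and $g\notin A$. The same argument applies to $B$ and $C$.

Extending the three arcs by $E$ at both ends thus gives arcs containing $A$, $B$ and $C$. Any two of these have total length less than $q$. Consequently, $(A,B)$ and $(A,C)$ lift to pairs of integer sets with the same sumset sizes. Both pairs have excess $r$, by maximality of $T$.

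The set $A$ contains two consecutive elements of $A^\circ$. The $3k-4$ theorem therefore shows that each lifted set misses at most $r+1$ integers between its endpoints. This is (II). ∎

## 6. Proofs of the main results

### Proof of Theorem 2

Suppose first that $G$ is finite. Put $C=-(G\setminus(A+B))$. Then $(A,B,C)$ is a maximal aperiodic trio of excess $r$. Apply Theorem 4, and let $(\alpha,\beta,\gamma)$ be the conflict modulo $L$. Its uniqueness and (C2) give (a). The local trio is maximal and has excess $r$, which gives (b).

The three alternatives of Theorem 4 give those of (c). In case (III), translate the nearby trio back to $(A',B',C')$ in $(\alpha,\beta,\gamma)$, and take $D'=(\alpha+\beta)\setminus(-C')$. The sets $A',B'$ are nonempty unless (I) holds.

For general $G$, translate so that $0\in A\cap B$, and pass to a nonzero finitely generated subgroup containing $A$ and $B$. We may then assume that $G=\mathbb Z^d\times F$, with $F$ finite and $d\ge1$. Put
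$$U=A\cup B\cup(-A)\cup(-B),\qquad k=10(|A+B|+n).$$
Choose a prime $p>k$ so large that the reduction map $\sigma:G\to(\mathbb Z/p\mathbb Z)^d\times F$ is injective on $kU+F$. In the finite group, every subgroup of order less than $p$ lies in $F$.

It follows that $\sigma(A+B)$ is aperiodic. An element extending $\sigma A$ or $\sigma B$ would lie in $\sigma(A+B)$, and would lift to an element extending $A$ or $B$. So the finite case applies to $(\sigma A,\sigma B)$. If it gives $L\le F$, all its conclusions lift directly.

Otherwise $|L|\ge p$, so $\sigma A$ and $\sigma B$ each lie in a single $L$-coset. We show that the theorem holds for $(A,B)$ with the subgroup $G$ in place of $L$. Parts (a) and (b) are trivial. We may assume $|A|,|B|>n$, and then the image pair satisfies (II) or (III).

In case (II), $\sigma A$ contains two consecutive terms of its progression. So the difference is $\sigma(d_0)$ for some $d_0\in A-A$. Both progressions contain $0$. By injectivity, they lift to progressions of difference $d_0$ with the required properties.

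In case (III), let $(A',B',D')$ be the model and let $a'\in A'$. The subset $a'+(B'\cap\sigma B)$ of $D'$ has more than
$$n-|\sigma B\setminus B'|\ \ge\ |D'\setminus\sigma(A+B)|$$
elements, so it meets $\sigma(A+B)$. Hence $A'\subseteq\sigma(3U)$, and likewise $B'\subseteq\sigma(3U)$. The common period has order at most $|A'|<p$, so it lies in $F$. Replace $D'$ by $D'\cap\sigma(6U+F)$. The result is still a periodic model, at no greater distance, and it lifts to $G$. ∎

### Substitution

Under (a) and (b), the set $D_1=(A+B)\setminus(\alpha+\beta)$ is $L$-periodic, and $|D_1|=|A\setminus\alpha|+|B\setminus\beta|$. For any nonempty $A'\subseteq\alpha$ and $B'\subseteq\beta$,
$$\big((A\setminus\alpha)\cup A'\big)+\big((B\setminus\beta)\cup B'\big)=D_1\cup(A'+B').\tag{10}$$
So a model for $(A_0,B_0)$ inside $\alpha,\beta,\alpha+\beta$ yields a model for $(A,B)$ at the same distance.

### Proof of Theorem 1

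First suppose that Theorem 2 applies to $(A,B)$. We find a model within distance $3n\le9\cdot10^{10}r$. By (10), it suffices to find one for $(A_0,B_0)$ inside the given cosets.

* In case (III) the model is given.
* In case (II), take $(P,Q,P+Q)$. Its distance is at most $3(r+1)$.
* If $|A_0|\le n$, take $(\{a\},B_0,a+B_0)$ with $a\in A_0$. Its distance is $2|A_0|+r-1$. The case $|B_0|\le n$ is symmetric.
* Suppose that $Z=(\alpha+\beta)\setminus(A_0+B_0)$ has at most $n$ elements. It is nonempty, since $A+B$ is aperiodic. For $z\in Z$, take $\big(A_0,\ \beta\setminus(z-A_0),\ (\alpha+\beta)\setminus\{z\}\big)$. Its distance is $2|Z|+r-1$.

For a general pair, add elements one at a time without changing $A+B$. If the excess reaches $0$, we have a model at distance $r$. Otherwise, after fewer than $r$ steps, we reach a non-extendible pair of excess $r_1$ with $1\le r_1\le r$.

Both of its sets are periodic under $H=\operatorname{Stab}(A+B)$. Their images in $G/H$ satisfy the hypotheses of Theorem 2, with excess $r_1/|H|\ge1$. Pulling back the model found above gives total distance at most $r+9\cdot10^{10}r_1\le10^{11}r$. ∎

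### Proof of Corollary 3

The set $A+B$ is aperiodic. Enlarge $(A,B)$ to a non-extendible pair with the same sumset, adding $j$ elements in total. Kneser's theorem gives $j\le r+1$. Apply Theorem 2 to the new pair, which has excess $r-j$.

In case (I) or (III), one of $A$, $B$, $A+B$ differs from a periodic set in at most $10^{10}(r+2)+j$ elements. This is excluded by hypothesis, so (II) holds.

Replace $A_0,B_0$ by $P,Q$. By (10), the resulting pair has excess $-1$. Each of the original sets has gained at most $j+(r-j+1)=r+1$ elements. ∎

## References

1. T. Boothby, M. DeVos, A. Montejano, A new proof of Kemperman's theorem, *Integers* 15 (2015), A15.
2. J.-M. Deshouillers, G. A. Freiman, A step beyond Kneser's theorem for abelian finite groups, *Proc. London Math. Soc.* 86 (2003), 1–28.
3. B. Green, I. Z. Ruzsa, Sets with small sumset and rectification, *Bull. London Math. Soc.* 38 (2006), 43–52.
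4. J. T. Griesmer, Semicontinuity of structure for small sumsets in compact abelian groups, *Discrete Analysis* 2019:18.
5. D. J. Grynkiewicz, A step beyond Kemperman's structure theorem, *Mathematika* 55 (2009), 67–114; arXiv:0710.1041.
6. D. J. Grynkiewicz, *Structural Additive Theory*, Springer, 2013.
7. D. J. Grynkiewicz, The $3k-4$ theorem modulo a prime: high density for $A+B$, arXiv:2402.15028.
8. Y. O. Hamidoune, Hyper-atoms and the Kemperman's critical pair theory, arXiv:0708.3581.
9. Y. O. Hamidoune, A structure theory for small sum subsets, *Acta Arith.* 147 (2011), 303–327.
10. J. H. B. Kemperman, On small sumsets in an abelian group, *Acta Math.* 103 (1960), 63–88.
11. V. F. Lev, Small doubling in cyclic groups, arXiv:2010.03410.
12. V. F. Lev, P. Y. Smeliansky, On addition of two distinct sets of integers, *Acta Arith.* 70 (1995), 85–91.
13. M. B. Nathanson, *Additive Number Theory: Inverse Problems and the Geometry of Sumsets*, Springer, 1996.
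14. T. Tao, An inverse theorem for an inequality of Kneser, arXiv:1711.04337.
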